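\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{coro*}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{defi*}{Definition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{rema}[theorem]{Remark}
\newtheorem{conv}[theorem]{Convention}
\numberwithin{equation}{section}
\newcommand{\wM}{\widetilde M}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}

\begin{document}
\title[Suspensions among codimension one Anosov flows]{An invariant characterizing suspensions among codimension one Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Verjovsky conjectured that in dimension at least $4$ every codimension one Anosov flow is orbitally equivalent to a suspension. The counterexamples recently found by Fenley, Mann and Potrie have periodic orbits that are freely homotopic to inverses of periodic orbits. We prove that the conjecture cannot fail in any other way: a codimension one Anosov flow in dimension at least $4$ is either a suspension or has exponentially many such orbits. No assumption is made on the manifold, on invariant volumes or on the regularity of the foliations. The proof rests on a minimum principle in the leaf space, which allows us to associate to every non-suspension flow a finite graph whose cycles all produce such orbits. We also prove the conjecture when the codimension one foliation is $C^2$, or $C^{1+\alpha}$ for $\alpha$ above an explicit threshold, thus removing the volume hypothesis from theorems of Ghys and Simi\'c.
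\end{abstract}
\maketitle

\section{Introduction}
\subsection{General setting}
An Anosov flow has \emph{codimension one} if its strong stable or its strong unstable bundle is a line bundle. This covers all Anosov flows in dimensions $3$ and $4$. Such a flow can be studied through the action of the fundamental group on its orbit space and on the leaf space of its codimension one foliation \cite{Ba,Ve}.

In dimension $3$, this point of view has led to several kinds of classification results:
\begin{enumerate}
\item Barbot and Fenley \cite{Ba,Fe1,Fe2} described the structure of the orbit space. By their work, a flow is a suspension if and only if no periodic orbit is freely homotopic, up to powers, to the inverse of a periodic orbit.
\item Iakovoglou \cite{Ia} showed that finitely many orbits of rectangles in the orbit space, together with the combinatorics of their intersections, determine a transitive flow (see also \cite{BI}).
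\item Gabai--Li \cite{GL} and Bowden--Colin \cite{BC} proved that a closed hyperbolic $3$-manifold carries finitely many Anosov flows up to orbital equivalence.
\end{enumerate}

In dimension at least $4$, the classification was long expected to be trivial. Codimension one Anosov diffeomorphisms are conjugate to toral automorphisms \cite{Fr,Ne}, and Verjovsky's conjecture asserted that every codimension one Anosov flow is orbitally equivalent to the suspension of such an automorphism. For volume preserving flows, this was proved by Ghys \cite{Gh1} when the codimension one bundle is $C^2$, and by Simi\'c \cite{Si} when it is $C^{1+\alpha}$ for every $\alpha<1$.

The conjecture is however false. Fenley, Mann and Potrie \cite{FMP} constructed counterexamples on circle bundles over hyperbolic $3$-manifolds, using Cannon--Thurston maps. The classification problem is therefore open again in higher dimensions, where even the first step of the three-dimensional theory is missing:

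\begin{ques}\label{q.1}
What distinguishes suspensions from the other codimension one Anosov flows? Must every counterexample to Verjovsky's conjecture share some feature with those of \cite{FMP}?
\end{ques}

\begin{ques}\label{q.2}
In dimension $3$, a flow that is not a suspension can behave like one away from finitely many orbits. Is this possible in higher dimensions?
\end{ques}

We answer both questions. As in \cite{Ia}, we work with a group action and extract from it a finite combinatorial object. The planar arguments of the three-dimensional theory are not available; we use instead the fact that the stable leaves have dimension at least $2$.

\subsection{Reversible orbits and the minimum principle}
Fix a $C^\infty$ codimension one Anosov flow $\Phi$ on a closed connected manifold $M$ of dimension $n\geq 4$. After reversing time if necessary, we have $\dim E^u=1$ and $d:=\dim E^s=n-2\geq2$. Let $0<\lambda\leq\Lambda$ and $C>0$ be such that
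\begin{equation}\label{e.rates}
C^{-1}e^{-\Lambda t}\|v\|\leq\|D\Phi^tv\|\leq Ce^{-\lambda t}\|v\|\qquad(v\in E^s,\ t\geq0).
\end{equation}
We will say that $\Phi$ \emph{is a suspension} if it is orbitally equivalent to the suspension of a hyperbolic toral automorphism.

\begin{defi*}
A periodic orbit $\gamma$ is \emph{reversible} if there exist a periodic orbit $\gamma'$ and integers $a,b>0$ such that $\gamma^a$ is freely homotopic to $(\gamma')^{-b}$. We denote by $N(T)$ the number of reversible periodic orbits of period at most $T$.
\end{defi*}

A suspension has no reversible orbit, whereas the flows of \cite{FMP} have many, as their authors observe. Our main result is the following.

\begin{thmA}
Let $\Phi$ be a codimension one Anosov flow on a closed manifold of dimension at least $4$. Then either $\Phi$ is a suspension, or
$$\limsup_{T\to\infty}\frac1T\log N(T)\geq\lambda>0 .$$
In particular, Verjovsky's conjecture holds for $\Phi$ if and only if $\Phi$ has no reversible periodic orbit.
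\end{thmA}

The second sentence extends to all dimensions the theorem of Barbot and Fenley recalled above. The first one is false in dimension $3$. Indeed, the flow of Bonatti and Langevin \cite{BL} is not a suspension, but a transverse torus meets all its orbits except one. Now, a reversible orbit cannot meet a closed hypersurface transverse to the flow, since all periodic orbits have non-negative intersection number with it. The same observation gives a negative answer to Question \ref{q.2}:

\begin{coro*}
Suppose that $n\geq4$ and that a closed hypersurface transverse to $\Phi$ meets every periodic orbit, except for a set of orbits that is finite or has exponential growth rate less than $\lambda$. Then $\Phi$ is a suspension.
\end{coro*}

Theorem A is deduced from a structural result. Orient the strong unstable foliation of the universal cover $\wM$. For $p\in\wM$, let $I^+(p)$ be the set of weak stable leaves met by the positive strong unstable half-leaf of $p$. The next statement says that $I^+$ has no local minimum.

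\begin{thmB}[Minimum principle]
Suppose that $n\geq4$ and that $\Phi$ is not a suspension. Then for every $p\in\wM$, every neighbourhood of $p$ in its strong stable leaf contains a point $q$ such that $I^+(q)\subsetneq I^+(p)$.
\end{thmB}

Finally, we obtain a regularity criterion that does not involve an invariant volume.

\begin{thmC}
Suppose that $n\geq4$ and that the holonomy maps of the weak stable foliation are $C^{1+\alpha}$, where
$$1\geq\alpha>1-\frac{n-3}{n-2}\cdot\frac{\lambda}{\Lambda}.$$
Then $\Phi$ is a suspension. In particular, this is the case if the weak stable bundle is $C^2$, or $C^{1+\alpha}$ for every $\alpha<1$.
\end{thmC}

When $\lambda=\Lambda$, the threshold is $1/(n-2)$.

These results fall short of a complete classification. We do not determine whether every flow in the second case of Theorem A arises from a Cannon--Thurston map, nor whether its leaf space must be Hausdorff.

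\subsection{Structure of the paper}
In Section \ref{s.prelim}, we recall some classical facts, including the treatment of flows with a global product structure.

In Section \ref{s.rays}, we study the sets $I^+(p)$ when there is no such structure, and we introduce families of plaques that are finite up to the action of the fundamental group.

In Section \ref{s.B}, we prove Theorem B. In Section \ref{s.A}, we use it to construct a finite graph and we prove Theorem A. Theorem C is proved in Section \ref{s.C}, which does not depend on Sections \ref{s.B} and \ref{s.A}.

\section{Preliminaries}\label{s.prelim}
\subsection{The leaf space}
It suffices to prove our theorems with $\lambda$ slightly decreased and $\Lambda$ slightly increased. We may therefore choose a smooth Riemannian metric for which \eqref{e.rates} holds with $C=1$ and for which the backward flow shortens strong unstable arcs. We lift all objects to $\wM$ without changing notation.

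We write $D(p,r)$ and $\overline D(p,r)$ for the open and closed balls of radius $r$ about $p$ in its strong stable leaf. For $p,q$ in the same strong stable leaf and $t\geq0$, let $d_t(p,q)$ be the distance in the strong stable leaf between $\Phi^{-t}p$ and $\Phi^{-t}q$. Thus
\begin{equation}\label{e.dt}
e^{\lambda t}d_s\leq d_{s+t}\leq e^{\Lambda t}d_s .
\end{equation}

Let $\LL$ be the space of weak stable leaves of $\wM$, and let $S(p)\in\LL$ be the leaf of $p$. Orient the strong unstable foliation of $\wM$, and let $G\leq\pi_1(M)$ be the subgroup, of index at most $2$, preserving this orientation. For $s\in\R$, let $p[s]\in\LL$ be the leaf containing the point at signed distance $s$ from $p$ along its strong unstable leaf. We set
$$I(p)=\{p[s]:s\in\R\},\qquad I^+(p)=\{p[s]:s\geq0\}.$$
The set $I(p)$ depends only on the weak unstable leaf of $p$, and $I^+(p)$ only on its orbit.

We will use the following classical facts (see \cite{Ve,Ba,Ma}).

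\begin{itemize}
\item[(F1)] As $n\geq4$, the flow and its lifts to finite covers are transitive. Every weak stable leaf is dense in $\wM/G$.
\item[(F2)] A curve in $\wM$ transverse to the weak stable foliation meets each leaf at most once. The space $\LL$ is a simply connected $1$-manifold, possibly non-Hausdorff, and each $I(p)$ is an open interval of $\LL$. A weak stable leaf meets a foliation box in at most one plaque, and meets a weak unstable leaf in at most one orbit.
\item[(F3)] A weak stable leaf of $\wM$ is the product of a strong stable leaf, homeomorphic to $\R^d$, by the flow direction. Its stabilizer is trivial or infinite cyclic. If $g\in G\setminus\{1\}$ fixes the leaf, then $gp=\Phi^{-T}p$ for some $p$ in it and some $T\neq0$. In this case $S(p)$ is the only fixed point of $g$ in $I(p)$. It is repelling if $T>0$ and attracting if $T<0$.
\end{itemize}

We write $\Sigma<\Sigma'$ if a positively transverse arc goes from $\Sigma$ to $\Sigma'$. The set $[\Sigma,\Sigma']$ of leaves met by such an arc does not depend on the arc. In particular, if $I(p)$ contains two leaves, it contains all the leaves between them. By the local product structure, if $\Sigma\in I(p)$, then all the leaves near $\Sigma$ belong to $I(q)$ for all $q$ near $p$. Moreover, $S(q)\in I(p)$ whenever $p$ and $q$ are closer than a uniform constant.

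\subsection{Product flows}
We call $\Phi$ a \emph{product flow} if $I(p)=I(q)$ whenever $S(p)=S(q)$. The following result goes back to Solodov, Plante and Barbot (see \cite{Ba,Pl}). We recall its proof.

\begin{prop}\label{p.product}
A product flow is a suspension.
\end{prop}
\begin{proof}
Any two of the open sets $I(p)$ are equal or disjoint, so they all coincide with $\LL$, and $\LL\cong\R$. By (F3), every non-trivial element of $G$ has at most one fixed point in $\LL$, and some elements have one. By (F1) the action is minimal, so $G$ is not abelian. Solodov's theorem \cite[Theorem 6.12]{Gh2} states that a non-abelian group of increasing homeomorphisms of $\R$, with no global fixed point and whose non-trivial elements have at most one fixed point, is semi-conjugate to a group of affine maps. By minimality, the semi-conjugacy is a conjugacy.

By (F3), the logarithm of the slope is a class in $H^1(\wM/G;\R)$ that has the same strict sign on all periodic orbits. Its transfer to $M$ has the same property. A transitive Anosov flow admitting such a class has a global cross-section \cite{Fried}. The return map is a codimension one Anosov diffeomorphism, hence is conjugate to a toral automorphism \cite{Fr,Ne}.
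\end{proof}

\subsection{Closing pseudo-orbits}
We will use Anosov's closing lemma in the following form (see \cite{FH}).

\begin{lemm}\label{l.closing}
There is a constant $C_*$ such that the following holds for all small $\delta>0$ and all $t\geq1$. Let $g\in G$, $m\geq1$, and let $(q_j)_{j\in\mathbb Z}$ be points of $\wM$ such that $q_{j+m}=gq_j$ and $\operatorname{dist}(\Phi^{-t}q_j,q_{j+1})\leq3\delta$. Then there are points $y_j$ and times $t_j$ such that
$$y_{j+m}=gy_j,\qquad y_{j+1}=\Phi^{-t_j}y_j,\qquad|t_j-t|\leq C_*\delta,$$
and $\operatorname{dist}(\Phi^{-s}y_j,\Phi^{-s}q_j)\leq C_*\delta$ for all $s\in[0,t]$.
\end{lemm}

\section{Rays and plaques}\label{s.rays}
\subsection{Rays covered by a stable set}
\begin{defi}
A \emph{ray} is a subset of $\LL$ of the form $\{p[s']:0\leq s'<s\}$, where $0<s\leq\infty$. If $s<\infty$, we will say that $p$ \emph{exits} this ray \emph{after length $s$} and \emph{through} the leaf $p[s]$. A set $A\subset\wM$ \emph{covers} a subset of $\LL$ if this subset is contained in $I(a)$ for every $a\in A$.
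\end{defi}

Suppose that a subset $A$ of a strong stable leaf covers a ray $J$ starting at the weak stable leaf of $A$. For every $a\in A$, either $I^+(a)=J$, or $a$ exits $J$ through some leaf $c(a)$. As $\LL$ may be non-Hausdorff, $c(a)$ may depend on $a$. However, if $a$ exits $J$, then every nearby $a'\in A$ satisfies $J\cup\{c(a)\}\subset I(a')$. Therefore:

\begin{rema}\label{r.colour}
The set of points of $A$ that exit $J$ is open in $A$, and $c$ is locally constant on it.
\end{rema}

For a compact subset $A$ of a strong stable leaf, set $J(A)=\bigcap_{a\in A}I^+(a)$. If $A$ covers a leaf, then by compactness it covers a neighbourhood of that leaf. Hence $J(A)$ is a ray.

\begin{lemm}\label{l.first}
If $A$ is compact and connected, then $J(A)=I^+(\xi)$ for some $\xi\in A$.
\end{lemm}
\begin{proof}
Otherwise, every point of $A$ exits $J(A)$. By Remark \ref{r.colour}, they all do so through the same leaf. This leaf then belongs to $J(A)$, which is absurd.
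\end{proof}

The next lemma is a version of a classical argument for codimension one diffeomorphisms \cite{Ne}.

\begin{lemm}\label{l.sphere}
For all small $r>0$ and all $\eta\in\wM$, the sphere $\partial\overline D(\eta,r)$ contains a point $q$ with $I^+(q)\subset I^+(\eta)$.
\end{lemm}
\begin{proof}
For small $r$, the ball $B=\overline D(\eta,r)$ is a closed $d$-disc. As $d\geq2$, its boundary is connected. By Lemma \ref{l.first}, it suffices to show that $J(\partial B)=J(B)$. Suppose the contrary. Then $J(B)=[S(\eta),\Sigma)$ for some $\Sigma\in J(\partial B)$.

Identify the space of orbits of each weak stable leaf with $\R^d$. For every $\Sigma'\in[S(\eta),\Sigma]$, the sphere $\partial B$ projects along weak unstable leaves to a topological sphere in the space of orbits of $\Sigma'$. Let $B_{\Sigma'}$ be the union of this sphere and of the bounded component of its complement. If $\Sigma'<\Sigma$, the projection is defined and injective on all of $B$. By invariance of domain, it sends $B$ onto $B_{\Sigma'}$.

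Since $B_\Sigma$ is compact, it also projects to every $\Sigma'<\Sigma$ close enough to $\Sigma$. For the same reason as before, its image is $B_{\Sigma'}$. Thus the weak unstable leaves meeting $B$ are exactly those meeting $B_\Sigma$. It follows that $\Sigma\in J(B)$, a contradiction.
\end{proof}

\subsection{Flows that are not product flows}
If $\Phi$ is not a product flow, then for at least one of the two orientations we have:
\begin{itemize}
\item[$(\star)$] there exist $p_0,q_0$ in the same strong stable leaf and $s_0>0$ such that $p_0[s_0]\notin I(q_0)$.
\end{itemize}

\begin{lemm}\label{l.witness}
Assume $(\star)$. For every $r>0$ there exists $R>0$ with the following property. If a ball $D(p,r)$ covers a ray $J$ starting at $S(p)$, then some point of $D(p,r)$ exits $J$ after length at most $R$.
\end{lemm}
\begin{proof}
Let $\Sigma_0=p_0[s_0]$, and choose $r_0$ such that $q_0\in D(p_0,r_0)$. There is an open neighbourhood $V$ of $p_0$ such that for every $p'\in V$:
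\begin{itemize}
\item $\Sigma_0=p'[s]$ for some $s\in(0,2s_0)$;
\item $D(p',r_0)$ meets the weak unstable leaf of $q_0$.
\end{itemize}
Hence, for every $p'\in G\cdot V$, there are $s\in(0,2s_0)$ and $q'\in D(p',r_0)$ with $p'[s]\notin I(q')$.

By (F1) and compactness, there is $a>0$ such that $\Phi^{[-a,a]}(D(x,a))$ meets $G\cdot V$ for every $x\in\wM$. Apply this to $x=\Phi^{-T}p$. We obtain $z\in D(p,ae^{-\lambda T})$ and $\tau\in[T-a,T+a]$ such that $p'=\Phi^{-\tau}z\in G\cdot V$. Take $s,q'$ as above and let $q=\Phi^\tau q'$. If $T$ is large enough, depending only on $r$, both $z$ and $q$ lie in $D(p,r)$.

The leaf $p'[s]$ equals $z[s']$ for some $s'>0$ bounded by a constant $R$ depending only on $T$. This leaf is not in $I(q)$, so it is not in $J$. As $J\subset I^+(z)$, the point $z$ exits $J$ after length at most $s'$.
\end{proof}

\subsection{Families of plaques}
The following objects will play the role that the rectangles of a Markovian family play in \cite{Ia}.

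\begin{defi}\label{d.plaques}
A \emph{$\delta$-family} is a union $\XX$ of finitely many $G$-orbits in $\wM$ with the following property. For every $p\in\wM$ there is $x\in\XX$, at distance less than $\delta$ from $p$, whose \emph{plaque} $Q(x):=\overline D(x,\delta)$ meets the weak unstable leaf of $p$. We will say that such an $x$ is \emph{adapted} to $p$.
\end{defi}

By the local product structure, the lift of any sufficiently dense finite subset of $\wM/G$ is a $\delta$-family. If $\delta$ is small and $x$ is adapted to $p$, then every weak unstable leaf meeting $Q(x)$ also meets $D(p,1)$.

\section{The minimum principle}\label{s.B}
In this section we assume $(\star)$ and prove the conclusion of Theorem B. By Proposition \ref{p.product}, a flow that is not a suspension satisfies $(\star)$ for one orientation. We will see in Remark \ref{r.both} that it then satisfies $(\star)$ for both.

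\begin{prop}\label{p.minimum}
Assume $(\star)$. For all $\xi\in\wM$ and $r>0$, the ball $D(\xi,r)$ does not cover $I^+(\xi)$. Consequently, it contains a point $\eta$ with $I^+(\eta)\subsetneq I^+(\xi)$.
\end{prop}

The second assertion follows from the first by applying Lemma \ref{l.first} to a path in $D(\xi,r)$ joining $\xi$ to a point that does not cover $I^+(\xi)$.

We prove the first assertion by contradiction. Suppose that $D=D(\xi,r)$ covers $J=I^+(\xi)$, and let
$$Z=\{q\in D: I^+(q)=J\}.$$
Every $a\in D\setminus Z$ exits $J$ through a leaf $c(a)$, which we call the \emph{colour} of $a$. Let $R$ be given by Lemma \ref{l.witness} for balls of radius $1$. For $k\in\mathbb N$, we call $a\in D\setminus Z$ a \emph{$k$-witness} if $\Phi^{-k}a$ exits $J$ after length at most $R$. A $k$-witness is also a $(k+1)$-witness. Applying Lemma \ref{l.witness} to the balls $D(\Phi^{-k}q,1)$, we get:
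\begin{equation}\label{e.witness}
\begin{gathered}
\text{for all large $k$, every $q\in D(\xi,r/2)$ is at $d_k$-distance}\\
\text{less than $1$ from a $k$-witness.}
\end{gathered}
\end{equation}

Set $C_0=(3e^\Lambda+1)/(1-e^{-\lambda})$. Given a colour $\Sigma$, we will say that $q\in Z\cap D(\xi,r/2)$ is \emph{$\Sigma$-marked} if for all large $k$ there is a $k$-witness of colour $\Sigma$ at $d_k$-distance at most $C_0$ from $q$. The next two lemmas contradict each other.

\begin{lemm}\label{l.many}
For some colour $\Sigma$, there are infinitely many $\Sigma$-marked points.
\end{lemm}
\begin{proof}
Let $D'=D(\xi,r/4)$. By \eqref{e.witness}, at least one colour occurs in $D'$.

\textit{The case of a single colour.} Suppose that only one colour $\Sigma$ occurs in $D'$. By \eqref{e.witness}, every point of $Z\cap D'$ is $\Sigma$-marked. By Lemma \ref{l.sphere}, every small sphere about $\xi$ contains a point $q$ with $I^+(q)\subset J$, and hence a point of $Z$. The lemma follows in this case.

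\textit{The case of several colours.} By Remark \ref{r.colour}, there are open balls $B_1,B_2\subset D'$ of constant and distinct colours. Let $\Sigma$ be the colour of $B_1$. As $d\geq2$, there are infinitely many pairwise disjoint compact arcs in $D'$ joining $B_1$ to $B_2$. It suffices to show that every neighbourhood of such an arc $\sigma$ contains a $\Sigma$-marked point. Indeed, any finite number of these arcs have disjoint neighbourhoods.

Call $(a,b)$ a \emph{$k$-pair} if $a,b$ are $k$-witnesses with $d_k(a,b)\leq3$ and $c(a)=\Sigma\neq c(b)$. Take $k_0$ large. Choose a finite sequence of points running along $\sigma$, with consecutive points at $d_{k_0}$-distance at most $1$. Replace each of them by a nearby $k_0$-witness using \eqref{e.witness}. The first witness is in $B_1$ and the last one is in $B_2$. Hence two consecutive witnesses form a $k_0$-pair $(a_{k_0},b_{k_0})$, with $a_{k_0}$ at $d_{k_0}$-distance at most $1$ from $\sigma$.

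Suppose that a $k$-pair $(a_k,b_k)$ has been constructed. Its two points are $(k+1)$-witnesses, and by \eqref{e.dt} they are joined by a path of $d_{k+1}$-length at most $3e^\Lambda$. Repeat the previous procedure along this path, keeping $a_k$ and $b_k$ as first and last witnesses. We obtain a $(k+1)$-pair $(a_{k+1},b_{k+1})$ with
$$d_{k+1}(a_k,a_{k+1})\leq3e^\Lambda+1 .$$
By \eqref{e.dt}, if $k_0$ is large the whole construction takes place in $D(\xi,r/2)$, and $a_k$ and $b_k$ converge to a common point $q$ with $d_k(a_k,q)\leq C_0$ for all $k\geq k_0$.

The point $q$ is a limit of points of colour $\Sigma$ and of points of other colours. By Remark \ref{r.colour} it has no colour, so $q\in Z$. Thus $q$ is $\Sigma$-marked. Its distance to $\sigma$ is at most $(C_0+1)e^{-\lambda k_0}$, which is as small as we wish.
\end{proof}

The first step of the next proof is in the spirit of Fenley's study of non-separated leaves \cite{Fe2}.

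\begin{lemm}\label{l.few}
For every colour $\Sigma$, there are finitely many $\Sigma$-marked points.
\end{lemm}
\begin{proof}
Let $H$ be the stabilizer of $\Sigma$ in $G$, and fix $o\in\wM$.

\textit{Step 1: there is $C_1$ such that, for every $\Sigma$-marked point $q$ and all large $k$, the point $\Phi^{-k}q$ is at distance at most $C_1$ from $H\cdot o$.}

Fix a $\delta$-family $\XX$ with $\delta$ small. For $x\in\XX$, consider the open interval
$$\widehat I(x)=\bigcap_{a\in Q(x)}I(a).$$
Call $\Sigma'\in\LL$ an \emph{end leaf} of $x$ if the leaves of $\widehat I(x)$ converge to $\Sigma'$ as they tend to the upper end of this interval. The leaves meeting a given foliation box form an open Hausdorff subset of $\LL$, so at most one of them is an end leaf of $x$. Hence only finitely many end leaves of $x$ meet a given ball. It follows that the set
$$\mathcal E=\{(x,\Sigma'):\Sigma'\text{ is an end leaf of }x,\ \operatorname{dist}(x,\Sigma')\leq C_0+R+\delta\}$$
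consists of finitely many $G$-orbits. Therefore the points $x$ with $(x,\Sigma)\in\mathcal E$ form finitely many $H$-orbits.

Now let $q$ be $\Sigma$-marked, let $k$ be large, and let $x$ be adapted to $\Phi^{-k}q$. Every weak unstable leaf meeting $Q(x)$ meets $D(\Phi^{-k}q,1)$, which is contained in $\Phi^{-k}D$. Hence $J\subset\widehat I(x)$. One of these weak unstable leaves is that of $q$, so $\widehat I(x)\subset I(q)$. As $I^+(q)=J$, the ray $J$ is a terminal part of $\widehat I(x)$. Thus $\Sigma$ is an end leaf of $x$. Since $q$ is $\Sigma$-marked, $\Sigma$ passes within distance $C_0+R$ of $\Phi^{-k}q$. We conclude that $(x,\Sigma)\in\mathcal E$, which proves Step 1.

\textit{Step 2: counting.}

By (F3), $H=\langle h\rangle$ is trivial or infinite cyclic. Let $q_1,\dots,q_N$ be distinct $\Sigma$-marked points. Choose $k_1$ such that, for $k\geq k_1$, Step 1 applies to all of them and they are at mutual $d_k$-distance at least $1$. Choose integers $j(i,k)$ such that
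$$\operatorname{dist}(\Phi^{-k}q_i,h^{j(i,k)}o)\leq C_1 ,$$
taking $j(i,k)=0$ if $H$ is trivial. As $H$ acts properly, we have $|j(i,k+1)-j(i,k)|\leq C_2$ for a constant $C_2$ independent of the $q_i$. Therefore the $N(m-k_1)$ points
$$\Phi^{-k}q_i\qquad(1\leq i\leq N,\ k_1<k\leq m)$$
lie in a union of at most $2C_2m+O(1)$ balls of radius $C_1$, as $m\to\infty$.

These points all belong to the leaf $S(\xi)$. Any two of them are either at distance at least $1$ in a common strong stable leaf, or in strong stable leaves separated by a flow time at least $1$. A plaque of a small foliation box thus contains at most one of them, and by (F2) so does the box itself. Every ball of radius $C_1$ is covered by a bounded number $C_3$ of such boxes. Hence
$$N(m-k_1)\leq C_3\,(2C_2m+O(1)).$$
Letting $m\to\infty$ gives $N\leq2C_2C_3$.
\end{proof}

This finishes the proof of Proposition \ref{p.minimum}.

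\section{Proof of Theorem A}\label{s.A}
Suppose that $\Phi$ is not a suspension. By Proposition \ref{p.product}, we may assume $(\star)$. Fix a $\delta$-family $\XX$, where $\delta$ is small with respect to the constants of the local product structure and of Lemmas \ref{l.closing} and \ref{l.sphere}. Then fix a large $t$, and set
$$K=\lfloor\delta e^{\lambda t}/4\rfloor .$$

\subsection{Associating a finite graph to the flow}
\begin{lemm}\label{l.edges}
For every $x\in\XX$ there is a set $E(x)\subset D(x,2\delta)$ of $K$ points, at mutual $d_t$-distance at least $1$, such that
$$I^+(q)\subsetneq J(Q(x))\qquad\text{for all }q\in E(x).$$
\end{lemm}
\begin{proof}
By Lemma \ref{l.first}, $J(Q(x))=I^+(\xi)$ for some $\xi\in Q(x)$. By Proposition \ref{p.minimum}, there is $\eta\in D(\xi,\delta/2)$ with $I^+(\eta)\subsetneq I^+(\xi)$. For $i=1,\dots,K$, Lemma \ref{l.sphere} gives a point $q$ at distance $ie^{-\lambda t}\leq\delta/4$ from $\eta$ with $I^+(q)\subset I^+(\eta)$. By \eqref{e.dt}, these points are at mutual $d_t$-distance at least $1$.
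\end{proof}

For every $q\in E(x)$, choose $x'\in\XX$ adapted to $\Phi^{-t}q$, and draw an edge from $x$ to $x'$ labelled by $q$. As $G$ acts freely on $\XX$, all these choices can be made equivariantly. The quotient by $G$ is a finite directed graph $\mathcal G$, in which every vertex has $K$ outgoing edges.

A closed path of length $m$ in $\mathcal G$ lifts to a bi-infinite path with vertices $x_j$ and labels $q_j\in E(x_j)$. There is $g\in G$ such that $x_{j+m}=gx_j$ and $q_{j+m}=gq_j$. Since $\operatorname{dist}(\Phi^{-t}q_j,q_{j+1})\leq3\delta$, Lemma \ref{l.closing} provides points $y_j$ on a single orbit, with
\begin{equation}\label{e.period}
gy_0=\Phi^{-T}y_0,\qquad0<T\leq m(t+1).
\end{equation}
This orbit projects to a periodic orbit of $M$, which we associate to the closed path.

\subsection{Cycles of the graph are reversible}
\begin{prop}\label{p.reversible}
The periodic orbit associated to any closed path of $\mathcal G$ is reversible.
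\end{prop}
\begin{proof}
Let $S_*=S(y_0)$, which is the weak stable leaf of every $y_j$. As $y_j$ is $O(\delta)$-close to $x_j$, the leaf $S_*$ belongs to $I(a)$ for every $a\in D(x_j,2\delta)$. Write $I_*(a)$ for the set of leaves of $I(a)$ that are $\geq S_*$, and consider the rays
$$J_j=\bigcap_{a\in Q(x_j)}I_*(a).$$

For every $a\in D(x_j,2\delta)$, one passes from $I^+(a)$ to $I_*(a)$ by adding or removing the same half-open interval, namely the one between $S(x_j)$ and $S_*$. Lemma \ref{l.edges} therefore gives $I_*(q_j)\subsetneq J_j$. On the other hand, $Q(x_{j+1})$ meets the weak unstable leaf of $q_j$, so $J_{j+1}\subset I_*(q_j)$. Thus $J_{j+1}\subsetneq J_j$ for all $j$. As $g$ fixes $S_*$, we obtain
$$gJ_0=J_m\subsetneq J_0 .$$

Hence $g$ restricts to an increasing map of the half-open interval $J_0$ into itself. By \eqref{e.period} and (F3), $S_*$ is repelling, so $g\Sigma>\Sigma$ for all $\Sigma>S_*$ close to $S_*$. If instead $\Sigma\in J_0\setminus gJ_0$, then $g\Sigma<\Sigma$. Consequently, $g$ has a smallest fixed point $\Sigma_1>S_*$ in $J_0$, and it moves all the points of $(S_*,\Sigma_1)$ towards $\Sigma_1$.

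The leaf $\Sigma_1$ is therefore not repelling. By (F3), it contains a point $w$ with $gw=\Phi^{T'}w$ for some $T'>0$. So $g$ represents a positive power of the periodic orbit of $w$, and $g^{-1}$ represents a positive power of the periodic orbit of $y_0$.
\end{proof}

\begin{rema}\label{r.both}
In the above proof, $S_*$ and $\Sigma_1$ both lie in $J_0$. Some weak unstable leaf therefore meets both of them. On the other hand, $S_*\notin I(w)$ by (F3). Since $S_*<\Sigma_1=S(w)$, this is property $(\star)$ for the opposite orientation. Proposition \ref{p.minimum} thus holds for both orientations, which completes the proof of Theorem B.
\end{rema}

\subsection{Counting the orbits}
All the row sums of the adjacency matrix of $\mathcal G$ equal $K$, so its spectral radius is $K$. Hence there is $x\in\XX$ such that the number $P_m$ of closed paths of length $m$ based at its image satisfies $\limsup P_m^{1/m}\geq K$. We lift all these paths so that $x_0=x$.

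We claim that distinct closed paths of length $m$ give distinct orbits in $\wM$. Indeed, let $j\geq0$ be the first index at which two such paths have different labels $q_j\neq q_j'$. Both labels belong to the same set $E(x_j)$. Suppose that the corresponding points $y_j,y_j'$ lie on the same orbit. As they are both $O(\delta)$-close to $x_j$, (F2) and (F3) show that they differ by a flow time $O(\delta)$. By Lemma \ref{l.closing},
$$\operatorname{dist}(\Phi^{-s}q_j,\Phi^{-s}q'_j)=O(\delta)\qquad\text{for all }s\in[0,t],$$
with a constant independent of $t$. However, $d_s(q_j,q_j')$ increases continuously from at most $4\delta$ to at least $1$. It therefore takes a value $c_0$, fixed independently of $\delta$ and so small that points at strong stable distance $c_0$ are at distance at least $c_0/2$ in $\wM$. For $\delta$ small, this is a contradiction.

We have thus found $P_m$ distinct orbits in $\wM$, all passing $O(\delta)$-close to $x$. By Proposition \ref{p.reversible} and \eqref{e.period}, they project to reversible orbits of period at most $m(t+1)$. A periodic orbit of period at most $T$ has $O(T)$ lifts passing this close to $x$, since they correspond to visits to a small ball of $M$ separated by a definite time. Therefore
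$$\limsup_{T\to\infty}\frac1T\log N(T)\geq\frac{\log K}{t+1}.$$
The right-hand side tends to $\lambda$ as $t\to\infty$.

Finally, a suspension has a global cross-section, and hence no reversible orbit. This concludes the proof of Theorem A. \qed

\section{Proof of Theorem C}\label{s.C}
As in \cite{Gh1}, our goal is to show that the weak stable foliation is transversely affine. The invariant volume will be replaced by a sum of distortions over many disjoint paths, an idea reminiscent of \cite{DKN}. In this section, $C$ and $c$ denote positive constants independent of $k$.

\subsection{Affine coordinates on unstable leaves}
Let $j_t(p)=\|D\Phi^{-t}|_{E^u(p)}\|$. For $y$ in the strong unstable leaf of $p$, the limit
$$\rho_p(y)=\lim_{t\to\infty}j_t(y)/j_t(p)$$
exists, and $\log\rho_p$ is uniformly Lipschitz on unit arcs about $p$. Integrating $\rho_p$ from $p$ defines an increasing map $\psi_p:I(p)\to\R$ with $\psi_p(S(p))=0$. Replacing $p$ by another point of its weak unstable leaf changes $\psi_p$ by an affine map. In particular,
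\begin{equation}\label{e.scale}
\psi_{\Phi^{-t}p}=j_t(p)\,\psi_p .
\end{equation}
The image of every $\psi_p$ contains a fixed neighbourhood of $0$, so \eqref{e.scale} shows that $\psi_p$ is onto.

For $p,q$ in the same weak stable leaf $S$ and $\Sigma\in I(p)\cap I(q)$, set
$$\Delta_{p,q}(\Sigma)=\log\frac{d\psi_q}{d\psi_p}(\Sigma)-\log\frac{d\psi_q}{d\psi_p}(S).$$
This quantity depends only on the orbits of $p$ and $q$, and $\Delta_{p,q}+\Delta_{q,q'}=\Delta_{p,q'}$ wherever all terms are defined. By hypothesis and compactness, there is $\varepsilon>0$ such that if $q\in\overline D(p,3)$ and $|\psi_p(\Sigma)|\leq\varepsilon$, then $\Sigma\in I(q)$ and
\begin{equation}\label{e.holder}
|\Delta_{p,q}(\Sigma)|\leq C|\psi_p(\Sigma)|^\alpha .
\end{equation}

\subsection{The holonomy is affine}
\begin{prop}\label{p.affine}
Under the hypothesis of Theorem C, the map $\psi_q\circ\psi_p^{-1}$ is affine on $\psi_p(I(p)\cap I(q))$, for all $p,q\in\wM$.
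\end{prop}
\begin{proof}
Let $B=\overline D(p,r)$, where $r$ is small and independent of $p$. Let $\Sigma$ be any leaf so close to $S(p)$ that $\Sigma\in I(q)$ and $|\psi_q(\Sigma)|\leq\varepsilon$ for all $q\in B$. We first show that the function $F(q)=\Delta_{p,q}(\Sigma)$ vanishes on $B$.

Applying \eqref{e.holder} at the point $\Phi^{-k}q$ and using \eqref{e.scale}, we get
\begin{equation}\label{e.osc}
|F(q)-F(q')|\leq C\,j_k(q)^\alpha\qquad\text{if }q,q'\in B\text{ and }d_k(q,q')\leq3 .
\end{equation}
In particular, $F$ is continuous. Let $E_k$ be a maximal subset of $B$ whose points are at mutual $d_k$-distance at least $1$.

\textit{An upper bound.} By \eqref{e.dt}, we have $\#E_k\leq Ce^{d\Lambda k}$. Since $r$ is small, there is a fixed small $c_0>0$ such that the projections to $M$ of the orbit segments from $\Phi^{-k}q$ to $q$, for $q\in E_k$, are pairwise $c_0$-apart at some time. The sets of points that $(c_0/3)$-shadow these segments are thus disjoint. By the volume lemma of Bowen and Ruelle \cite[Lemma 4.2]{BR}, the volume of each such set is comparable to the inverse of the unstable Jacobian along the segment, that is, to $j_k(q)$. Hence $\sum_{q\in E_k}j_k(q)\leq C$. By H\"older's inequality,
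\begin{equation}\label{e.upper}
\sum_{q\in E_k}j_k(q)^\alpha\leq C(\#E_k)^{1-\alpha}\leq Ce^{(1-\alpha)d\Lambda k}.
\end{equation}

\textit{A lower bound.} Suppose that $F$ is not constant. Then there are $a>0$ and a smoothly embedded tube $[0,1]\times[0,1]^{d-1}\to B$ such that $F$ varies by at least $a$ between the endpoints of each arc $[0,1]\times\{z\}$. Among these arcs, we can choose $ce^{(d-1)\lambda k}$ that are at mutual distance at least $10e^{-\lambda k}$, hence at mutual $d_k$-distance at least $10$.

Each chosen arc is covered by the open unit $d_k$-balls centred at the points of $E_k$ that are at $d_k$-distance less than $1$ from it. We can therefore join its endpoints by a chain of distinct such points, with steps of $d_k$-length at most $2$. By \eqref{e.osc}, the sum of $j_k(q)^\alpha$ over this chain is at least $a/C$. Different arcs give disjoint chains, so
\begin{equation}\label{e.lower}
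\sum_{q\in E_k}j_k(q)^\alpha\geq c\,e^{(d-1)\lambda k}.
\end{equation}

Our hypothesis on $\alpha$ reads $(1-\alpha)d\Lambda<(d-1)\lambda$. Thus \eqref{e.upper} and \eqref{e.lower} are incompatible for large $k$, and $F\equiv F(p)=0$.

Any two orbits in the same weak stable leaf pass through a common ball of the above form. Hence $\Delta_{p,q}$ vanishes near $S$ for all $p,q$ in the same leaf $S$. Now take arbitrary $p,q\in\wM$. Each leaf of $I(p)\cap I(q)$ meets the weak unstable leaves of both $p$ and $q$. It follows that $\psi_q\circ\psi_p^{-1}$ is locally affine. Its domain is an interval, so it is affine.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that $\Phi$ is not a suspension. By Proposition \ref{p.product}, we may assume $(\star)$. Let $A$ be a closed strong stable ball and let $J=J(A)$. By Lemma \ref{l.first}, $J=I^+(\xi)$ for some $\xi\in A$, so $\psi_\xi(J)=[0,\infty)$. By Lemma \ref{l.witness}, some $z\in A$ exits $J$ after a finite length, so $\psi_z(J)$ is bounded. This contradicts Proposition \ref{p.affine}.
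\end{proof}

\end{document}
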